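\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=16cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\bd}{\partial_\infty}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}

\title{Complete Convex Surfaces with Prescribed Metric in Minkowski Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete, simply connected smooth surface of negative curvature is isometric to an entire strictly convex spacelike graph in the Minkowski space $\R^{2,1}$. No bound on the curvature or on its derivatives is assumed. When every sector of the surface has infinite total curvature, any orientation-preserving homeomorphism from its ideal boundary to $\bd\HH^2$ is the boundary value of the Gauss map of such an embedding, and it determines the embedding up to translation. We also realize every complete CAT(0) metric on the plane on an entire convex spacelike graph.
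\end{abstract}

\maketitle

\section{Introduction}

The Weyl problem is the problem of describing the intrinsic metrics of convex surfaces. It was first posed for the sphere, but in Euclidean space it has an equally complete solution for open surfaces \cite{Ale,Pog}.

\begin{theorem}[Alexandrov, Pogorelov]\label{euclid}
Every complete metric on the plane with non-negative curvature in the sense of Alexandrov is induced on an unbounded, possibly degenerate, convex surface of $\R^3$. If the metric is smooth and has positive curvature, then the surface is smooth.
\end{theorem}

For negative curvature, the theorems of Hilbert and Efimov exclude such a statement in $\R^3$. The natural ambient space is then the Minkowski space $\R^{2,1}$, in which convex spacelike surfaces have non-positive curvature.

The Weyl problem in $\R^{2,1}$ is well understood when a closed surface group acts. Labourie and Schlenker \cite{LS} embedded the universal cover of any closed negatively curved surface, equivariantly under a Fuchsian group. By a theorem of Trapani and Valli \cite{TV}, one can instead prescribe the linear part of the holonomy. Smith \cite{Smi} used this to prescribe two metrics at once. Polyhedral versions are due to Fillastre and Prosanov \cite{FP}, and Fillastre and Slutskiy \cite{FS} treated closed surfaces with locally CAT(0) metrics.

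Much less is known without a group action. Polyhedral metrics were considered by Il'khamov and Sokolov \cite{IS}. Bonsante, Seppi and Smillie \cite{BS17,BSS} constructed entire surfaces with prescribed curvature function, but there the induced metric is not prescribed, and it can be incomplete. The recent advances \cite{DS,PSS,Zha} on Weyl problems concern hyperbolic and anti-de Sitter geometry. To our knowledge, the best result for complete metrics in $\R^{2,1}$ is the following.

\begin{theorem}[Chen, Yin \cite{CY}]
A complete, simply connected smooth surface whose curvature is bounded above by a negative constant has a smooth isometric embedding in $\R^{2,1}$.
\end{theorem}

Their surface lies between a light cone and a hyperboloid. This forces the Gauss map to be onto, which is impossible if, for instance, the total curvature is finite. So the Lorentzian counterpart of Theorem \ref{euclid} was left open.

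\begin{question}\label{main-question}
Is every complete smooth metric of negative curvature on the plane induced on a smooth convex surface in $\R^{2,1}$? Is every complete CAT(0) metric on the plane induced on a convex surface in $\R^{2,1}$?
\end{question}

We answer both parts positively. In this paper a \emph{Hadamard surface} is a complete, simply connected, oriented smooth Riemannian surface with curvature $K<0$.

\begin{theorem}\label{first}
Every Hadamard surface has a smooth isometric embedding in $\R^{2,1}$ whose image is the graph of a strictly convex function on $\R^2$.
\end{theorem}

The embedding is not unique, and our second result describes the freedom. The Gauss map of a spacelike surface is its future unit normal, which takes values in $\HH^2$. A \emph{convex embedding} is an embedding as in Theorem \ref{first} whose Gauss map preserves orientation. A \emph{sector} is a region bounded by two distinct geodesic rays with the same origin.

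\begin{theorem}\label{second}
Let $S$ be a Hadamard surface and let $\psi:\bd S\to\bd\HH^2$ be an orientation-preserving homeomorphism. There is a convex embedding of $S$ whose Gauss map extends continuously to $\psi$ if and only if
\begin{equation}\tag{V}\label{V}
\text{every sector of $S$ has infinite total curvature.}
\end{equation}
This embedding is then unique up to translation, and its Gauss map is a diffeomorphism onto $\HH^2$.
\end{theorem}

Condition \eqref{V} is a form of the visibility axiom of Eberlein and O'Neill \cite{EO}. It holds as soon as $K\le -c\,d(o,\cdot)^{-2}$ outside a compact set, for some $c>0$ and $o\in S$. For $S=\HH^2$, Theorem \ref{second} is the existence and uniqueness of the minimal Lagrangian extension of a circle homeomorphism \cite{BSch,BS18,LTW}. For data invariant under a closed surface group, existence and uniqueness among equivariant embeddings are due to Trapani and Valli.

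Our last result concerns metrics with no regularity. We call a convex function $u:\R^2\to\R$ \emph{spacelike} if its Lipschitz constant on each disc is less than $1$. The induced distance on its graph is the infimum of the Minkowski lengths of Lipschitz paths.

\begin{theorem}\label{third}
Every complete CAT(0) space homeomorphic to the plane is isometric to the graph of a spacelike convex function $u:\R^2\to\R$.
\end{theorem}

The existence proofs follow the scheme used by Mesbah \cite{Mes} in $\HH^3$ and in anti-de Sitter space, which goes back to Bonsante, Danciger, Maloni and Schlenker \cite{BDMS}. One approximates the metric and the data at infinity by data on closed surfaces, solves the closed problems, and passes to the limit. In \cite{Mes} the limit is controlled through pinched curvature and bounded derivatives. Without such bounds the approximating surfaces could become lightlike. We prevent this by prescribing their Gauss maps at infinity, and by showing that this alone bounds the Gauss maps on compact sets.

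We prove no uniqueness statement when \eqref{V} fails, nor in Theorem \ref{third}.

\begin{question}
Which data at infinity determine a convex embedding of an arbitrary complete CAT(0) plane?
\end{question}

\section{Outline of the paper}

Section \ref{prelim} contains the facts we need on Hadamard surfaces and convex embeddings. There we introduce a weak boundary condition for the Gauss map, which makes sense on any Hadamard surface, and we derive from it the estimate on which the existence proofs rest. In Section \ref{smooth} we construct the closed surfaces, bound the principal curvatures, and prove Theorem \ref{first}. In Section \ref{boundary} we prove Theorem \ref{second}. Its uniqueness part comes from a linear elliptic equation attached to a pair of embeddings. In Section \ref{cat} we deduce Theorem \ref{third} from the smooth case.

\section{Preliminaries}\label{prelim}

\subsection{Hadamard surfaces}

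We refer to \cite[Part II]{BH}. A Hadamard surface $(S,g)$ is compactified by its ideal boundary $\bd S$ into a closed disc. For a unit vector $v$, we denote by $v^+\in\bd S$ the endpoint of the ray tangent to $v$. For each $p$, the map $v\mapsto v^+$ is a homeomorphism from the unit circle $T^1_pS$ to $\bd S$.

The angle sum of a geodesic triangle is at most $\pi$, and so is the integral of $|K|$ over it. Comparison with the Euclidean plane gives
\begin{equation}\label{angle}
\angle_q(p,p')\le\arcsin\frac{d(p,p')}{d(p,q)}\qquad\text{if } d(p,p')<d(p,q).
\end{equation}

\begin{lemma}\label{rays}
Let $S$ be a Hadamard surface and $o\in S$.
\begin{enumerate}
\item If $c$ is a unit speed ray and $s>d(o,c(0))$, then $\angle_o(c(s),c(\infty))\le\arcsin\big(d(o,c(0))/s\big)$.
\item Assume \eqref{V}. Let $p_i\to\zeta\in\bd S$, and let $A\subset\bd S\setminus\{\zeta\}$ be compact. Then the measure of $\{v\in T^1_{p_i}S: v^+\in A\}$ tends to $0$.
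\end{enumerate}
\end{lemma}

\begin{proof}
For $s'>s$, the triangle $(o,c(s),c(s'))$ has angle $\pi-\angle_{c(s)}(c(0),o)$ at $c(s)$. Its angle at $o$ is therefore at most $\angle_{c(s)}(c(0),o)$, and (1) follows from \eqref{angle}.

For large $i$, the rays from $p_i$ to the points of $A$ subtend at $o$ an angle bounded from below. We claim that they all meet a fixed ball. Otherwise there are geodesic segments which leave every compact set and subtend at $o$ an angle bounded from below. Along a subsequence, the triangles that they span with $o$ eventually contain each compact part of a fixed sector. The integral of $|K|$ over this sector is then at most $\pi$, against \eqref{V}. The claim and \eqref{angle} give (2).
\end{proof}

\subsection{Convex surfaces in Minkowski space}

We equip $\R^{2,1}$ with the form $\langle x,x\rangle=x_1^2+x_2^2-x_3^2$. The hyperbolic plane $\HH^2$ is the set of future unit timelike vectors, and $\overline{\HH}^2$ is the set of future causal directions. Lengths of arcs of $\bd\HH^2$ are measured as angles at $e_3=(0,0,1)$.

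Let $X:S\to\R^{2,1}$ be a smooth isometric immersion of a Hadamard surface, with Gauss map $N$. Its shape operator $B$ satisfies
\begin{equation}\label{structure}
dN=dX\circ B,\qquad \nabla^2X=g(B\cdot,\cdot)N,\qquad \det B=-K,\qquad d^\nabla B=0 .
\end{equation}
Conversely, every self-adjoint $B$ satisfying the last two equations comes from an immersion. For $a\in\HH^2$, put $t_a=-\langle X,a\rangle$ and $\nu_a=-\langle N,a\rangle=\cosh d(a,N)$. Then
\begin{equation}\label{height}
\nabla^2t_a=\nu_aB,\qquad |\nabla t_a|^2=\nu_a^2-1,\qquad \nabla\nu_a=B\nabla t_a .
\end{equation}

For $a=e_3$ we drop the index and write $X=(Y,t)$, with $Y:S\to\R^2$. Since $|dY|^2=g+dt^2$ is complete, $Y$ is a diffeomorphism, and $Y^{-1}$ is $1$-Lipschitz. So $X$ is an embedding onto the graph of a function $u:\R^2\to\R$, and
\begin{equation}\label{graph}
\nu=(1-|Du|^2)^{-1/2},\qquad \det D^2u=-K\nu^{-4}.
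\end{equation}
Thus $X$ is a convex embedding exactly when $B$ is positive definite and $N$ preserves orientation.

\subsection{The Gauss map along geodesics}

Let $X$ be a convex embedding. To $v\in T^1_pS$ we associate the closed half-plane
$$H(v)=\{[\xi]\in\overline{\HH}^2:\ \langle dX(v),\xi\rangle\ge0\}.$$
It consists of $N(p)$ and of the points seen from $N(p)$ at an angle at most $\pi/2$ from $dX(v)\in T_{N(p)}\HH^2$.

\begin{definition}
The embedding $X$ is \emph{adapted} to a map $\psi:\bd S\to\bd\HH^2$ if $\psi(v^+)\in H(v)$ for every unit vector $v$.
\end{definition}

The first part of the next lemma is the Lorentzian form of Liberman's lemma on geodesics of convex surfaces.

\begin{lemma}\label{liberman}
Let $X$ be a convex embedding.
\begin{enumerate}
\item For every future causal vector $\xi\neq0$, the function $-\langle X,\xi\rangle$ is strictly convex along geodesics.
\item If $N$ extends continuously to $\psi$, then $X$ is adapted to $\psi$.
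\item If $X$ is adapted to $\psi$ and $\psi(v^+)=[\xi]$, then $\langle dX(v),\xi\rangle>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{structure}, because $\langle N,\xi\rangle<0$. So along the ray $c$ tangent to $v$, the function $\langle dX(c'(s)),\xi\rangle$ is strictly decreasing. Hence $N(c(s))\in H(c'(s))\subset H(v)$ for $s\ge0$, and letting $s\to\infty$ gives (2). In (3) we have $\langle dX(v),\xi\rangle>\langle dX(c'(1)),\xi\rangle\ge0$.
\end{proof}

\begin{lemma}\label{key}
Let $X$ be adapted to $\psi$ and let $p\in S$. There is an arc $I\subset T^1_pS$ of length $\pi/2$ such that $\{\psi(v^+):v\in I\}$ lies in an arc of length at most $10/\nu(p)$.
\end{lemma}

\begin{proof}
Let $r=d(e_3,N(p))$, which we may assume positive. Let $\partial_r$ be the unit vector at $N(p)$ pointing away from $e_3$, and let $I$ be the set of $v$ for which $dX(v)$ makes an angle at most $\pi/4$ with $\partial_r$. For $v\in I$, the point $\psi(v^+)$ is seen from $N(p)$ at an angle $\beta\le3\pi/4$ from $\partial_r$. The angle $\alpha$ at $e_3$ between $N(p)$ and $\psi(v^+)$ satisfies $\tan(\alpha/2)=e^{-r}\tan(\beta/2)$. Therefore
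$$2\alpha\le4\tan(3\pi/8)\,e^{-r}\le 10/\cosh r .\qedhere$$
\end{proof}

\section{Smooth metrics}\label{smooth}

In this section we prove the following more precise form of Theorem \ref{first}.

\begin{theorem}\label{adapted}
Let $S$ be a Hadamard surface and let $\psi:\bd S\to\bd\HH^2$ be an orientation-preserving homeomorphism. Then $S$ has a convex embedding adapted to $\psi$.
\end{theorem}

\subsection{Approximation by closed surfaces}

The closed case is the following theorem. See \cite{Smi} for its formulation with Codazzi tensors.

\begin{theorem}[Trapani, Valli \cite{TV}]\label{TV}
Let $\Sigma$ be a closed oriented surface, with a smooth metric $g$ of negative curvature and a hyperbolic metric $h$. There is a diffeomorphism $f$ isotopic to the identity such that $f^*h=g(B\cdot,B\cdot)$, where $B$ is $g$-self-adjoint, positive definite, and satisfies $d^\nabla B=0$.
\end{theorem}

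\begin{corollary}\label{closed}
Let $\Gamma$ act freely, properly and cocompactly by orientation-preserving isometries on a Hadamard surface $S$ and on $\HH^2$. Let $\phi:S\to\HH^2$ be an equivariant orientation-preserving homeomorphism, with boundary extension $\partial\phi$. Then $S$ has a convex embedding adapted to $\partial\phi$.
\end{corollary}

\begin{proof}
The map $\phi$ is a quasi-isometry, so $\partial\phi$ exists and is a homeomorphism. Theorem \ref{TV} gives an equivariant diffeomorphism $f:S\to\HH^2$ which pulls back the hyperbolic metric to $g(B\cdot,B\cdot)$. It is at bounded distance from $\phi$, so it extends to $\partial\phi$.

Since $d^\nabla B=0$, the curvature of $g(B\cdot,B\cdot)$ is $K/\det B$. Hence $\det B=-K$, and $B$ is the shape operator of a convex embedding. Its Gauss map and $f$ pull back the hyperbolic metric to the same metric, so they agree after we apply an element of $\SO_0(2,1)$. We conclude by Lemma \ref{liberman}(2).
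\end{proof}

We now close up a large ball of $S$. As in \cite{BDMS}, we use reflections in the sides of right-angled polygons.

\begin{proposition}\label{approx}
Let $S$ and $\psi$ be as in Theorem \ref{adapted}, and let $o\in S$. There are Hadamard surfaces $S_n$ containing the ball $B(o,n)$ of $S$, homeomorphisms $\psi_n:\bd S_n\to\bd\HH^2$, and convex embeddings $X_n$ of $S_n$ adapted to $\psi_n$, such that
$$\psi_n(v^{+}_n)\longrightarrow\psi(v^+)$$
uniformly for $v$ in compact subsets of $T^1S$. Here $v_n^+$ is the endpoint of $v$ in $\bd S_n$.
\end{proposition}

\begin{proof}
In polar coordinates at $o$ we have $g=dr^2+G(r,\theta)^2d\theta^2$, with $G_{rr}=-KG>0$. We use $\theta$ as a coordinate on $\bd S$.

\emph{The polygon in the source.} Choose $b,c>0$ such that, for all $\theta$, we have $ce^{br}<G$ at $r=n$ and $ce^{br}>G$ at $r=n+1$. Let $\mu(x,y)$ be a regularized maximum: it is smooth and convex, $\mu_x,\mu_y\ge0$, $\mu_x+\mu_y=1$, and $\mu=\max(x,y)$ outside a thin neighbourhood of the diagonal. Put
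$$\widetilde G=G\ \text{ for } r\le n,\qquad \widetilde G=\mu(G,ce^{br})\ \text{ for } n\le r\le n+1,\qquad \widetilde G=ce^{br}\ \text{ for } r\ge n+1 .$$
If the neighbourhood is thin enough, $\widetilde G$ is smooth. Moreover $\widetilde G_{rr}>0$, so $dr^2+\widetilde G^2d\theta^2$ has negative curvature. For $r\ge n+1$ it equals $(d\theta^2+dy^2)/(by)^2$, where $y=e^{-br}/(bc)$.

Take a large integer $m\ge n+3$ and put $\theta_j=\pi j/m$ for $j\in\mathbb Z/2m$. In the coordinates $(\theta,y)$, let $\sigma_j$ be the half-circle with centre $(\theta_j,0)$ and radius $\pi/(\sqrt2\,m)$. These are geodesics contained in $\{r>n+1\}$. Consecutive ones are orthogonal and the others are disjoint. They bound a compact right-angled polygon $P\supset B(o,n)$.

\emph{The polygon in the target.} For even $j$, let $\sigma_j^*$ be the geodesic of $\HH^2$ with endpoints $\psi(\theta_j\pm\pi/(2m))$. These geodesics cut off half-planes with disjoint closures. For odd $j$, let $\sigma_j^*$ be the common perpendicular of $\sigma^*_{j-1}$ and $\sigma^*_{j+1}$. The $\sigma_j^*$ bound a compact right-angled polygon $P^*$. For each $j$, the ideal arc separated from $P^*$ by $\sigma_j^*$ lies in $\psi([\theta_{j-2},\theta_{j+2}])$.

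\emph{The surfaces.} The reflections in the sides of $P^*$ generate a discrete group $W$, which tiles $\HH^2$ by copies of $P^*$. Let $S_n$ be obtained by gluing copies of $P$ in the same pattern. Its metric is smooth, because $P$ has right angles and constant curvature near its sides. A homeomorphism $P\to P^*$ matching the sides extends to a $W$-equivariant homeomorphism $\phi_n:S_n\to\HH^2$. In particular $S_n$ is a Hadamard surface. We apply Corollary \ref{closed} to a torsion-free orientation-preserving subgroup of finite index in $W$, and obtain $X_n$ adapted to $\psi_n=\partial\phi_n$.

\emph{Convergence.} We also use the angle $\theta$ at $o$ as a coordinate on $\bd S_n$. The ray of angle $\theta$ leaves $P$ through a side $\sigma_j$ with $|\theta-\theta_j|\le\pi/(2m)$. It never crosses again the complete geodesic of $S_n$ containing this side, and $\phi_n$ maps that geodesic to $\sigma_j^*$. So $\psi_n(\theta)\in\psi([\theta_{j-2},\theta_{j+2}])$, and $\psi_n\to\psi$ uniformly as functions of $\theta$.

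Finally, let $v$ be based in $B(o,R)$, with $n>2R$. The rays tangent to $v$ in $S$ and in $S_n$ agree up to time $n-R$. By Lemma \ref{rays}(1), the coordinates of $v^+$ and $v_n^+$ differ by at most $2\arcsin(R/(n-R))$, which tends to $0$.
\end{proof}

\subsection{Bounds on the principal curvatures}

The next lemma is an interior estimate of Pogorelov type \cite{Pog}. Related results for spacelike surfaces are in \cite{Sch,CY}. We denote the principal curvatures by $\kappa_1\ge\kappa_2>0$, and put $k=-K=\kappa_1\kappa_2$.

\begin{lemma}\label{pogorelov}
Let $X$ be a convex embedding, $a\in\HH^2$, $b\in\R$ and $\eta=b-t_a$. Assume that $D=\{\eta\ge0\}$ is compact. Then $\eta\kappa_1\le C$ on $D$, where $C$ depends only on upper bounds on $D$ for $\eta$, $\nu_a$ and the $C^2$ norm of $\log k$.
\end{lemma}

\begin{proof}
In this proof we write $t,\nu$ for $t_a,\nu_a$. It is enough to bound $\eta\kappa_1$ at a maximum point of $\eta\kappa_1e^{2\nu}$ on $D$, and we may assume that $\eta>0$ and $\kappa_1\ge1$ there. Take an orthonormal frame which diagonalizes $B$ at this point, with $B_{11}=\kappa_1$, and extend it by radial parallel transport. The function
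$$\Phi=\log B_{11}+\log\eta+2\nu$$
has a local maximum at the point. Indices on functions and after commas denote covariant derivatives, and we put $\mathcal Lf=f_{11}/\kappa_1+f_{22}/\kappa_2$.

By the Codazzi equation $B_{ij,l}$ is symmetric, and the Ricci identity gives $B_{11,22}=B_{22,11}-k(\kappa_1-\kappa_2)$. Differentiating $\log\det B=\log k$ twice, we get
$$\sum_i\frac{B_{ii,11}}{\kappa_i}=(\log k)_{11}+\sum_{i,j}\frac{B_{ij,1}^2}{\kappa_i\kappa_j}\ \ge\ -C+\frac{B_{11,1}^2}{\kappa_1^2}+\frac{2B_{11,2}^2}{\kappa_1\kappa_2}.$$
This gives the first of the following three formulas, and the other two follow from \eqref{height}:
\begin{align*}
\mathcal L\log B_{11}&\ge-\kappa_1-C+\frac1{\kappa_2}\Big(\frac{B_{11,2}}{\kappa_1}\Big)^2,\\
\mathcal L\log\eta&=-\frac{2\nu}{\eta}-\frac{t_1^2}{\kappa_1\eta^2}-\frac{t_2^2}{\kappa_2\eta^2},\\
\mathcal L\nu&=g(\nabla\log k,\nabla t)+\nu(\kappa_1+\kappa_2)\ \ge\ \kappa_1-C .
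\end{align*}
The equation $\Phi_2=0$ reads $B_{11,2}/\kappa_1=t_2/\eta-2\kappa_2t_2$. So the two terms with $\kappa_2$ in the denominator have sum at least $-4t_2^2/\eta$. Hence
$$0\ \ge\ \mathcal L\Phi\ \ge\ \kappa_1-C-\frac{2\nu+4t_2^2}{\eta}-\frac{t_1^2}{\kappa_1\eta^2}.$$
Multiplying by $\eta$, we obtain $\eta\kappa_1\le C+C/(\eta\kappa_1)$, which bounds $\eta\kappa_1$.
\end{proof}

\subsection{The proof of the main theorem}

\begin{proof}[Proof of Theorems \ref{adapted} and \ref{first}]
Let $X_n=(Y_n,t_n)$ be given by Proposition \ref{approx}, translated so that $X_n(o)=0$.

Let $E\subset S$ be compact. The map $v\mapsto\psi(v^+)$ is continuous on $T^1S$ and injective on each fibre. So there is $\delta>0$ such that, for $p\in E$, it sends each arc of $T_p^1S$ of length $\pi/2$ to a set of diameter at least $2\delta$. For large $n$ the same holds for $v\mapsto\psi_n(v_n^+)$, with $\delta$ in place of $2\delta$. By Lemma \ref{key}, $\nu_n\le10/\delta$ on $E$.

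By \eqref{height}, the maps $X_n$ are then locally uniformly Lipschitz for the Euclidean norm of $\R^3$. After extraction they converge locally uniformly, and the corresponding $1$-Lipschitz convex functions $u_n$ converge to a convex function $u$. The map $Y_n^{-1}$ sends the disc of radius $R$ about $0$ into $B(o,R)$. So \eqref{graph} gives $c_R>0$ such that, for large $n$,
$$|Du_n|\le1-c_R\quad\text{and}\quad\det D^2u_n\ge c_R\quad\text{on this disc.}$$
The second inequality passes to $u$ in the sense of Monge--Amp\`ere measures. By a theorem of Alexandrov, a convex function of two variables with $\det D^2u\ge c>0$ in this sense is strictly convex, see \cite[Chapter 2]{Fig}.

Let $p\in S$, and let $l$ be an affine function supporting $u$ at $\lim Y_n(p)$. Its graph is a spacelike plane, with future unit normal $a$. By strict convexity $u-l$ is proper, so the convex sets $\{u_n\le l+1\}$ lie in a fixed disc for large $n$. We apply Lemma \ref{pogorelov} to $X_n$ and $a$, with
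$$\eta=(1-|Dl|^2)^{-1/2}\,(l+1-u_n)\circ Y_n .$$
The constant does not depend on $n$, and $\eta$ is bounded below by a positive constant on a fixed neighbourhood of $p$. So the shape operators $B_n$ are locally uniformly bounded.

The functions $t_n$ are therefore locally bounded in $C^2$. They solve
$$\det\nabla^2t_n=-K(1+|\nabla t_n|^2),$$
and this equation is locally uniformly elliptic along the sequence. The interior $C^{2,\alpha}$ and Schauder estimates \cite[Chapters 17 and 6]{GT} bound all their derivatives locally. By \eqref{height} and \eqref{structure} the same holds for $B_n$ and $X_n$.

So $X_n$ converges smoothly on compact sets to an isometric immersion $X$ of $S$. Its shape operator is non-negative with determinant $-K>0$, and its Gauss map preserves orientation. Hence $X$ is a convex embedding. The condition $\psi_n(v_n^+)\in H_n(v)$ passes to the limit, so $X$ is adapted to $\psi$.
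\end{proof}

\section{The Gauss map at infinity}\label{boundary}

\subsection{Extension to the boundary}

\begin{lemma}\label{extension}
Let $X$ be a convex embedding of $S$ adapted to a homeomorphism $\psi$. Then $N$ extends continuously to $\psi$ if and only if \eqref{V} holds. In this case $N$ is a diffeomorphism onto $\HH^2$.
\end{lemma}

\begin{proof}
If $N$ extends, it is a proper local diffeomorphism, hence a diffeomorphism, and its extension is a homeomorphism of closed discs. The image of a sector then contains a half-plane. Since the Jacobian of $N$ is $-K$, we get \eqref{V}.

Conversely, assume \eqref{V}. Suppose that $p_i\to\zeta\in\bd S$ while $N(p_i)$ stays outside a neighbourhood $U$ of $\psi(\zeta)$ in $\overline{\HH}^2$. Choose an open arc $A\ni\psi(\zeta)$ which is seen under an angle less than $\pi/2$ from every point of $\HH^2\setminus U$. The vectors $v\in T^1_{p_i}S$ such that $H(v)$ misses $A$ form a set of measure at least $\pi/2$. They satisfy $v^+\in\bd S\setminus\psi^{-1}(A)$, and this contradicts Lemma \ref{rays}(2).
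\end{proof}

\subsection{Comparing two embeddings}

We identify $\R^{2,1}$ with the symmetric $2\times2$ matrices, by sending $(z,x_3)\in\R^2\times\R$ to $x_3I+\widehat z$. Here $I$ is the identity matrix, and we put
$$\widehat z=\begin{pmatrix}z_1&z_2\\ z_2&-z_1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The quadratic form is $-\det$, and $F\in\SL(2,\R)$ acts by $F\cdot x=FxF^T$. The future null vectors are the matrices $ww^T$ with $w\in\R^2\setminus\{0\}$, and $\langle\widehat z,ww^T\rangle=\frac12w^T\widehat zw$. For $x\in\HH^2$ we have $J\cdot x=x^{-1}$.

Choose an oriented orthonormal frame $(E_1,E_2)$ on $S$, with $\nabla E_1=\omega\otimes E_2$, and use it to identify the tangent planes with $\R^2$. As $S$ is simply connected, a convex embedding defines a map $F:S\to\SL(2,\R)$, unique up to sign, such that $N=FF^T$ and $dX(v)=F\widehat vF^T$. The first two equations of \eqref{structure} become
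\begin{equation}\label{frame}
F^{-1}dF(v)=\tfrac12\big(\omega(v)J+\widehat{Bv}\big).
\end{equation}

Let $X_1,X_2$ be two convex embeddings of $S$, and put
$$M=F_2F_1^T:S\to\SL(2,\R),\qquad \overline B=\tfrac12(B_1+B_2).$$
A change of frame multiplies $F_1$ and $F_2$ on the right by the same rotation, so $M$ does not depend on the frame. This map is a version of the anti-de Sitter surface associated with an area-preserving map \cite{BSch,BS18}. The equation it satisfies is a finite form of Weingarten's equation for infinitesimal bendings.

\begin{lemma}\label{M}
The map $M$ has the following properties.
\begin{enumerate}
\item $dM(v)=F_2\,\widehat{\overline Bv}\,F_1^T$.
\item Each entry $f$ of $M$ satisfies $\operatorname{div}(\overline B^{-1}\nabla f)=(\tr\overline B)\,f$.
\item $\tr\big(M(p)^{-1}M(q)\big)\ge2$ for all $p,q\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{frame}, as $J^T=-J$. It shows that the components of $\overline B^{-1}\nabla M$ are $F_2\widehat E_iF_1^T$. At a given point we may assume $\omega=0$. The divergence there is
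$$\tfrac12F_2\sum_{i}\Big(\widehat{B_2E_i}\,\widehat E_i+\widehat E_i\,\widehat{B_1E_i}\Big)F_1^T .$$
The matrices $\widehat E_1,\widehat E_2$ anticommute and have square $I$, and $B_1,B_2$ are symmetric. So the sum equals $(\tr B_1+\tr B_2)I$, which proves (2).

For (3), use a parallel frame along the geodesic $c$ from $p$ to $q$, with $E_2=c'$. Then $P_i=F_i(p)^{-1}F_i\circ c$ solves $P_i'=\frac12P_i\widehat{B_iE_2}$ with $P_i(0)=I$. The off-diagonal entries of $\widehat{B_iE_2}$ equal $g(B_ic',c')>0$, so $P_i$ has non-negative entries. The matrix $M(p)^{-1}M(q)$ is conjugate to the final value of $P_2P_1^T$. This has non-negative entries and determinant $1$, so its trace is at least $2$.
\end{proof}

We now write
$$M=f_1I-f_0J+\widehat y,\qquad\text{so that}\qquad f_1=\tfrac12\tr M,\quad f_0=\tfrac12\tr(JM),\quad f_0^2+f_1^2=1+|y|^2 .$$

\begin{lemma}\label{f}
Assume that $N_1$ and $N_2$ extend continuously to the same homeomorphism $\psi$. After a choice of the sign of $F_2$, the following hold.
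\begin{enumerate}
\item $|f_0|<1$ on $S$, and $\inf f_1>0$.
\item For $c<1$ and $C<\infty$, the set $\{|f_0|\le c,\ f_1\le C\}$ is compact.
\item Let $\alpha^2+\beta^2=1$. At a critical point of $\alpha f_0+\beta f_1$ we have $|\alpha f_0+\beta f_1|\le1$. For each $\beta_0>0$, the critical points of all these functions with $|\beta|\ge\beta_0$ lie in one compact set.
\item If $f_0$ vanishes identically, then $dX_1=dX_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p\in S$ and $w\ne0$, and choose $v\in T^1_pS$ with $\psi(v^+)=[ww^T]$. By Lemma \ref{liberman}, the quadratic form $\widehat v$ is positive on both $F_1^{-1}w$ and $F_2^{-1}w$. Being traceless, it cannot be positive on two orthogonal vectors. So $w^TM^{-1}w\ne0$ for all $w\neq0$. Since $M^{-1}=f_1I+f_0J-\widehat y$, this means $|f_1|>|y|$. We choose the sign so that $f_1>|y|$ on $S$. It follows that $|f_0|<1$.

If $f_1(q_i)\to0$, then $M(q_i)\to\pm J$ along a subsequence. Lemma \ref{M}(3) then gives $2|f_0(p)|=|\tr(M(p)^{-1}J)|\ge2$, a contradiction.

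(2) The map $M$ is bounded on this closed set. If the set is not compact, it contains points $p_i\to\zeta\in\bd S$ with $M(p_i)\to M_\infty$. We have $(MJ)\cdot N_1=MN_1^{-1}M^T=N_2$, so $M_\infty J$ fixes $\psi(\zeta)$. This is impossible, because $|\tr(M_\infty J)|\le2c<2$.

(3) Put $A=\beta I+\alpha J$ and $Z=F_1^TAF_2\in\SL(2,\R)$. Then $\alpha f_0+\beta f_1=\frac12\tr Z$, and its differential is $v\mapsto\frac12\tr(Z\,\widehat{\overline Bv})$. At a critical point the traceless symmetric part of $Z$ vanishes, so $Z\in\SO(2)$. This gives the bound.

Moreover, the equation $ZZ^T=I$ reads $A\cdot N_2=J\cdot N_1$, that is, $N_1=(\alpha I-\beta J)\cdot N_2$. For $|\beta|\ge\beta_0$ these matrices form a compact set of rotations without fixed points on $\bd\HH^2$. So the critical points cannot accumulate on $\bd S$.

(4) Take $A=J$ above. Every point is critical, so $Z=F_1^TJF_2=JF_1^{-1}F_2$ is a traceless rotation. Hence $F_2=\pm F_1$.
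\end{proof}

\subsection{The proof of Theorem \ref{second}}

\begin{proof}
Everything except uniqueness follows from Theorem \ref{adapted}, Lemma \ref{liberman}(2) and Lemma \ref{extension}. Let $X_1,X_2$ be two convex embeddings whose Gauss maps extend to $\psi$. By Lemma \ref{f}(4), it is enough to show that $f_0=0$. Exchanging the embeddings changes the sign of $f_0$, so suppose that $m_0=(f_0/f_1)(p_0)>0$ at some point $p_0$.

We first show that $f_0/f_1$ attains its supremum. Put $2\delta=\inf f_1$, and for $0<\epsilon<\delta$ let
$$D_\epsilon=\{f_0\ge0,\ f_0+\epsilon f_1\le1+\epsilon\delta\}.$$
On this set $f_0\le1-\epsilon\delta$ and $f_1$ is bounded, so it is compact by Lemma \ref{f}(2). As $\epsilon$ decreases to $0$, the sets $D_\epsilon$ increase and exhaust $\{f_0\ge0\}$. Take $\epsilon$ so small that $p_0\in D_\epsilon$. Let $m$ be the maximum of $f_0/f_1$ on $D_\epsilon$, attained at $p_\epsilon$. Then $m_0\le m\le1/(2\delta)$.

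Since $1+\epsilon\delta>\sqrt{1+\epsilon^2}$, Lemma \ref{f}(3) shows that $1+\epsilon\delta$ is a regular value of $f_0+\epsilon f_1$. So there is a Lagrange multiplier $\lambda\ge0$ with
$$d(f_0-mf_1)=\lambda\,d(f_0+\epsilon f_1)\quad\text{at }p_\epsilon,$$
and $\lambda=0$ unless $f_0+\epsilon f_1=1+\epsilon\delta$ there. Thus $p_\epsilon$ is a critical point of
$$(\lambda-1)f_0+(m+\lambda\epsilon)f_1,$$
with critical value $\lambda(1+\epsilon\delta)$. By Lemma \ref{f}(3) again,
$$\lambda^2(1+\epsilon^2)\le\lambda^2(1+\epsilon\delta)^2\le(\lambda-1)^2+(m+\lambda\epsilon)^2 .$$
This gives $2\lambda(1-m\epsilon)\le1+m^2$. As $m\epsilon\le1/2$, we get $\lambda\le1+m^2$.

So the coefficients $\lambda-1$ and $m+\lambda\epsilon$ are bounded independently of $\epsilon$, and the second is at least $m_0$. By the last part of Lemma \ref{f}(3), the points $p_\epsilon$ stay in a compact set. At an accumulation point as $\epsilon\to0$, the function $f_0/f_1$ attains its supremum $m_*>0$.

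The function $f_0-m_*f_1$ is non-positive, vanishes at a point, and solves the equation of Lemma \ref{M}(2). By the strong maximum principle it vanishes identically. Every point of $S$ is then critical for it, which contradicts Lemma \ref{f}(3).
\end{proof}

\section{CAT(0) metrics}\label{cat}

\subsection{Approximation by smooth metrics}

We use isothermal coordinates.

\begin{theorem}[Reshetnyak, Huber {\cite[\S7]{Res}, \cite{Hub}}]
A complete CAT(0) space homeomorphic to the plane is isometric to $(\Omega,d)$, where $\Omega$ is $\mathbb C$ or the unit disc with its usual topology, and
$$d(p,q)=\inf_c\int_c e^{\varphi}|dz|$$
for a subharmonic function $\varphi$. The infimum is over the rectifiable paths from $p$ to $q$.
\end{theorem}

The space $(\Omega,d)$ is proper, since it is a complete, locally compact length space. Average $\varphi$ against a smooth radial kernel supported at distances between $2^{-n-1}$ and $2^{-n}$, using the Euclidean metric on $\mathbb C$ or the hyperbolic metric on the disc, and add $|z|^2/n$. This gives smooth strictly subharmonic functions $\varphi_n$ which decrease to $\varphi$.

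The metrics $g_n=e^{2\varphi_n}|dz|^2$ have negative curvature. By monotone convergence along paths, their distances $d_n$ decrease to $d$. In particular they are complete, so $S_n=(\Omega,g_n)$ is a Hadamard surface.

\begin{lemma}\label{catbound}
There are convex embeddings $X_n$ of $S_n$ such that the functions $\nu_n$ are locally uniformly bounded on $\Omega$.
\end{lemma}

\begin{proof}
Let $(p_i)_{i\ge1}$ be dense in $\Omega$. Let $\mu_{n,i}$ be the image on $\bd S_n$ of the angle measure at $p_i$. The measure $\sum_i2^{-i}\mu_{n,i}$ has mass $2\pi$, full support and no atoms. So there is an orientation-preserving homeomorphism $\psi_n$ which sends it to the length measure of $\bd\HH^2$. Let $X_n$ be adapted to $\psi_n$, with $X_n(p_1)=0$. By Lemma \ref{key},
$$\nu_n(p_i)\le 2^i\cdot20/\pi\qquad\text{for all } n \text{ and } i.$$

The function $t_n$ is convex on $S_n$, and $|\nabla t_n|\le\nu_n$. Hence
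$$t_n\ge-\nu_n(p_1)\,d_1(p_1,\cdot)\qquad\text{and}\qquad t_n(p_i)\le\nu_n(p_i)\,d_1(p_1,p_i).$$
So the $t_n$ are locally uniformly bounded below, and are bounded at each $p_i$.

Let $E\subset\Omega$ be compact, and take a Euclidean circle in $\Omega$ surrounding $E$. Choose a finite cyclic chain of points $p_i$ which follows this circle closely, and join consecutive points by $g_n$-geodesics. The $d$-diameter of each segment is at most the $d_1$-distance between its ends. So for a fine enough chain, chosen independently of $n$, this closed polygon winds around every point of $E$. A complete $g_n$-geodesic through a point of $E$ meets the polygon in both directions. By convexity, $t_n$ is bounded on $E$ by its maximum over the chain.

Thus the $t_n$ are locally uniformly bounded. A unit ball for $d_n$ is contained in the unit ball for $d$ with the same centre. So convexity bounds $|\nabla t_n|$ locally, and \eqref{height} bounds $\nu_n$.
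\end{proof}

\subsection{The proof of Theorem \ref{third}}

It remains to identify the metric of the limit. For closed surfaces, the corresponding step is carried out in \cite{FS}.

\begin{proof}
Let $X_n=(Y_n,t_n)$ be as in Lemma \ref{catbound}, with $X_n(p_1)=0$. These maps are locally uniformly Lipschitz for $g_1$, so after extraction they converge to a map $X=(Y,t)$. We have $|Y(p)-Y(q)|\ge d(p,q)$. So $Y$ is injective and proper, and it is a homeomorphism onto $\R^2$ by invariance of domain. The image of $X$ is the graph of the convex function $u=\lim u_n$. Since $Y_n^{-1}$ sends each disc into a fixed $d$-ball, the bound on $\nu_n$ and \eqref{graph} show that $u$ is spacelike.

Let $d_u$ be the induced distance on the graph, and let $p,q\in\Omega$. We prove that $d_u(X(p),X(q))=d(p,q)$.

Let $c$ be a Lipschitz path in $\R^2$ from $Y(p)$ to $Y(q)$. At almost every $s$, both $c$ and $u\circ c$ are differentiable. At such a time $(u\circ c)'=\xi\cdot c'$ for every subgradient $\xi$ of $u$ at $c(s)$, because $u\circ c-\xi\cdot c$ has a minimum at $s$. The accumulation points of $Du_n(c(s))$ are such subgradients. So $(u_n\circ c)'\to(u\circ c)'$ almost everywhere. By dominated convergence, the lengths of the lifts of $c$ to the graphs of $u_n$ converge to the length of its lift to the graph of $u$. The former are at least
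$$d_n(p,q)-|Y_n(p)-Y(p)|-|Y_n(q)-Y(q)| .$$
Hence $d_u(X(p),X(q))\ge d(p,q)$.

Conversely, let $c_n:[0,1]\to S_n$ be the geodesic from $p$ to $q$. These paths stay in a fixed $d$-ball, so the curves $\gamma_n=X_n\circ c_n$ are uniformly Lipschitz. After extraction they converge to a Lipschitz path $\gamma$ from $X(p)$ to $X(q)$ in the graph of $u$. By Lemma \ref{liberman}(1), the functions $-\langle\gamma_n,\xi\rangle$ are convex for each future causal $\xi$, so their derivatives converge almost everywhere. Such vectors $\xi$ span $\R^{2,1}$, so $\gamma_n'\to\gamma'$ almost everywhere. Therefore
$$\langle\gamma',\gamma'\rangle=\lim d_n(p,q)^2=d(p,q)^2\quad\text{almost everywhere.}$$
The path $\gamma$ has length $d(p,q)$, and this gives the opposite inequality.
\end{proof}

\end{document}
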